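\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\tr}{tr}

\title{One-point concentration of the chromatic number\\ of a random regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
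For every sufficiently large fixed $d$, we prove that the chromatic number of the random $d$-regular graph takes one explicit value with high probability. This value is the one predicted by the cavity method of statistical physics, and there are no exceptional degrees.
\end{abstract}

\section{Introduction}

The colouring of random graphs has been studied since Erd\H os and R\'enyi \cite{ER} asked about it in 1960. Two models have received most of the attention. In the \emph{binomial random graph} $G_{n,p}$, each pair of $n$ labelled vertices is joined independently with probability $p$. The \emph{random regular graph} $G_{n,d}$ is a uniformly chosen $d$-regular graph on $n$ labelled vertices. Here $dn$ is even and, in this paper, $d\ge3$ is fixed. A \emph{$q$-colouring} of a graph $G$ gives each vertex one of $q$ colours so that the ends of each edge differ, and the \emph{chromatic number} $\chi(G)$ is the least $q$ for which one exists.

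A basic question is how many values the chromatic number is likely to take. Following Shamir and Spencer \cite{SS}, {\L}uczak \cite{Luczak} and Alon and Krivelevich \cite{AK} showed that for sparse $G_{n,p}$ two values suffice with high probability\footnote{That is, with probability tending to $1$ as $n\to\infty$. We abbreviate this to \emph{whp}.}. Achlioptas and Naor \cite{AN} identified these values when $np$ is constant. Dense graphs behave differently: Heckel \cite{Heckel} proved that $\chi(G_{n,1/2})$ is not concentrated on $n^{1/4-\epsilon}$ values, and Heckel and Riordan \cite{HR} raised the exponent to $\frac12-\epsilon$.

Even for sparse $G_{n,p}$, one value cannot be enough for every $p$, because the probability of being $q$-colourable is continuous in $p$. The degree of a regular graph is an integer, so this obstruction disappears, and one may hope that $d$ alone determines $\chi(G_{n,d})$.

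Frieze and {\L}uczak \cite{FL} found the asymptotic value $d/(2\log d)$ of $\chi(G_{n,d})$. Achlioptas and Moore \cite{AM} narrowed the possibilities to three explicit integers. Kemkes, P\'erez-Gim\'enez and Wormald \cite{KPW} reduced this to two, and to one for about half of all degrees. Coja-Oghlan, Efthymiou and Hetterich then proved the following.

\begin{theorem}[\cite{CEH}]\label{thm:CEH}
There is a sequence $\epsilon_q\to0$ such that $G_{n,d}$ is whp $q$-colourable if $d\le(2q-1)\log q-2\log2-\epsilon_q$, and whp not $q$-colourable if $d\ge(2q-1)\log q-1+\epsilon_q$.
\end{theorem}

This determines $\chi(G_{n,d})$ unless $d$ lies in one of the intervals, of length about $0.39$, between the two bounds. The lower end of such an interval corresponds to the \emph{condensation} transition, beyond which the expected number of colourings is exponentially larger than the typical number (see \cite{BCHRV} for the binomial model). The remaining degrees are therefore not accessible by the second moment of the number of colourings.

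The non-rigorous cavity method \cite{KPaW,ZK} predicts the answer for all degrees. For $0\le a\le 1/q$, let
\begin{equation}\label{eq:Sigma}
N_d(a)=\sum_{i=1}^q(-1)^{i-1}\binom qi(1-ia)^d,\qquad
\Sigma_{d,q}(a)=\log N_d(a)-\frac d2\log(1-qa^2),
\end{equation}
and let $d_q$ be the least integer $d\ge3$ for which $\Sigma_{d,q}$ takes a negative value on $[0,1/q]$. The prediction is that $q$-colourability is lost exactly at degree $d_q$. Ayre, Coja-Oghlan and Greenhill proved one direction by the interpolation method.

\begin{theorem}[\cite{ACG}]\label{thm:ACG}
If $q\ge3$ and $d\ge d_q$, then whp $\chi(G_{n,d})>q$.
\end{theorem}

We prove the other direction for large $q$. This determines the chromatic number for all but finitely many degrees.

\begin{theorem}\label{thm:main}
There is a constant $q_0$ such that, if $q\ge q_0$ and $3\le d<d_q$, then whp $\chi(G_{n,d})\le q$. Consequently, for every sufficiently large $d$, whp
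\[
\chi(G_{n,d})=\min\{q\ge3: d<d_q\}.
\]
\end{theorem}

The proof counts \emph{covers}, which are partial colourings that each stand for a whole cluster of colourings. Coja-Oghlan \cite{CO} used a version of covers to prove non-colourability. Second moment arguments for such objects were developed for satisfiability problems and independent sets by Coja-Oghlan and Panagiotou \cite{CP} and by Ding, Sly and Sun \cite{DSSnae,DSSind}, and our overall strategy comes from there. For colourings, the overlap of two solutions is a $q\times q$ matrix, and the overlap of two covers has about $q^4$ parameters. Our main tool is an entropy inequality which handles this optimisation without error terms.

An exact threshold would still not give one-point concentration, because it might be an integer. For random regular NAE-SAT this possibility is left open in \cite{DSSnae}, where it is shown that the probability of satisfiability would then stay away from both $0$ and $1$. The recent proofs that thresholds exist in models with independent constraints \cite{Carenini,Zakharov} do not decide the critical point either. For colourings, we exclude a tie by reducing a polynomial modulo a prime.

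\section{Proof of Theorem \ref{thm:main}}

\subsection{Outline}

Write
\[
d=(2q-1)\log q-\gamma .
\]
By Theorem \ref{thm:CEH} we may assume that $\gamma<2$, and we will see that $d<d_q$ forces $\gamma>0$.

In Section \ref{sec:prelim} we define covers and choose a critical point $a$ of $\Sigma_{d,q}$. The value $\Sigma=\Sigma_{d,q}(a)$ is non-negative since $d<d_q$, and in Section \ref{sec:tie} we show that it is positive. In Section \ref{sec:good} we select a class of \emph{good} covers, each of which extends to a $q$-colouring. Their number $Z$ has expectation $e^{\Sigma n+o(n)}$.

To estimate $\E Z^2$, we sort pairs of good covers by how their colour classes intersect. Pairs with a large intersection are shown to be negligible in Section \ref{sec:correlated}. For these we can afford to count colourings in place of covers. The other pairs need an exact argument, because $\Sigma$ may be extremely small. In Section \ref{sec:diffuse} we prove that they are dominated by pairs which look independent. In Section \ref{sec:finish} we evaluate the contribution of those pairs and apply small subgraph conditioning.

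\subsection{Preliminaries}\label{sec:prelim}

Logarithms are natural. The letter $C$ denotes an absolute constant which may change between occurrences. We fix a sufficiently small absolute constant $0<\delta<\frac1{100}$, on which $C$ does not depend, and take $q$ sufficiently large. The symbols $O_q$ and $o_q$ refer to $q\to\infty$. The symbols $O$, $o$ and $\sim$ refer to $n\to\infty$ with $q$ and $d$ fixed.

We use the configuration model: each of the $n$ vertices has $d$ numbered half-edges, and these are paired uniformly at random. The resulting multigraph is simple with probability bounded away from $0$, and is then distributed as $G_{n,d}$. Its numbers $X_\ell$ of $\ell$-cycles, $\ell\ge1$, are asymptotically independent Poisson variables with means $\lambda_\ell=(d-1)^\ell/(2\ell)$. We need the small subgraph conditioning theorem, which goes back to Robinson and Wormald and was applied to colourings in \cite{KPW}. Below, $(x)_j$ is the falling factorial.

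\begin{theorem}[{see \cite[Theorem 4.1]{Wormald}}]\label{thm:ssc}
Let $Z\ge0$ be a function of the pairing with $\E Z>0$, and let $t_\ell\ge0$ be constants with $\sum_\ell\lambda_\ell(t_\ell-1)^2<\infty$. Suppose that, for every finitely supported sequence $(j_\ell)$ of non-negative integers,
\begin{equation}\label{eq:ssc1}
\frac{\E\big[Z\prod_\ell(X_\ell)_{j_\ell}\big]}{\E Z}\to\prod_\ell(\lambda_\ell t_\ell)^{j_\ell},
\end{equation}
and that
\begin{equation}\label{eq:ssc2}
\frac{\E Z^2}{(\E Z)^2}\le\exp\Big(\sum_\ell\lambda_\ell(t_\ell-1)^2\Big)+o(1).
\end{equation}
Then $Z>0$ whp, conditional on the event that $X_\ell=0$ for all $\ell$ with $t_\ell=0$.
\end{theorem}

We write $H$ for entropy. If a random object $X$ has a given law and a \emph{reference} law, then $D(X)$ is the relative entropy of the first with respect to the second, and $D(X\mid Y)=D(X,Y)-D(Y)$. We use the joint convexity of relative entropy and the variational inequality
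\begin{equation}\label{eq:var}
D(X)\ge\E f(X)-\log\E_0\,e^{f(X)},
\end{equation}
where $\E_0$ refers to the reference law. The function $\varphi(r)=r\log r-r+1$ satisfies $(\sqrt r-1)^2\le\varphi(r)\le(r-1)^2$. Since $\varphi(r)/(r-1)^2$ is decreasing,
\begin{equation}\label{eq:phi}
b\,\varphi(x/b)\ge\frac{\log(M/b)-1}{M}\,(x-b)^2\qquad\text{for }0\le x\le M\text{ and }0<b<M .
\end{equation}

\paragraph{Covers.}
A \emph{message} is an element of $[q]\cup\{*\}$. The \emph{list} $L$ of a sequence of messages is the set of colours in $[q]$ which do not occur in it. A \emph{star} is a sequence $y=(y_1,\dots,y_d)$ of messages with a non-empty list. We say that half-edge $i$ \emph{receives} $y_i$. It \emph{sends} $x_i=c$ if the list of $(y_j)_{j\ne i}$ is $\{c\}$, and $x_i=*$ if this list has at least two elements. Its \emph{state} is
\[
e_i=(x_i,y_i)\in\mc E:=([q]\cup\{*\})^2\setminus\{(c,c):c\in[q]\}.
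\]
The \emph{reverse} of $e=(x,y)$ is $\bar e=(y,x)$. A \emph{cover} of a pairing assigns a star to each vertex so that paired half-edges have reverse states.

A star is \emph{frozen to $c$} if $L=\{c\}$, and then we put $z=c$. Otherwise it is \emph{free}, and we put $z=*$. For a frozen star, let $A$ be the set of colours which occur exactly once, and call the half-edges receiving these colours \emph{special}. For a free star, let $A=\emptyset$. Thus special half-edges send $*$, and all other half-edges send $z$. The \emph{label} of a star is $\Lambda=(L,A)$. We also put $T=A$ for a frozen star and $T=L$ for a free one.

In any cover,
\begin{equation}\label{eq:proper}
\text{if $u$ is frozen to $c$ and $v$ is adjacent to $u$, then $c\notin L_v$.}
\end{equation}
Indeed, either $u$ sends $c$ to $v$, or the half-edge at $u$ is special. In the second case $v$ sends a colour $c'\neq c$, so $L_v=\{c'\}$.

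Let $\pi$ be the distribution on messages with $\pi(c)=a$ for each colour and $\pi(*)=\theta=1-qa$. By inclusion--exclusion, $N_d(a)$ is the probability that $d$ independent messages with law $\pi$ have a non-empty list. Put
\[
\Phi=\log q+\frac d2\log(1-1/q).
\]

\begin{lemma}\label{lem:fixed}
Let $-1<\gamma<2$. There is a value $\theta=(1+o_q(1))/(2q)$ such that the list of $d-1$ independent messages with law $\pi$ satisfies $\Pb(|L|\ge2\mid L\ne\emptyset)=\theta$. The corresponding $a$ is a critical point of $\Sigma_{d,q}$, and
\begin{equation}\label{eq:Sigmasize}
\Sigma:=\Sigma_{d,q}(a)=\Phi-\frac{1+o_q(1)}{2q}=\frac{\gamma-1+o_q(1)}{2q}.
\end{equation}
\end{lemma}

\begin{proof}
Uniformly for $0\le\theta\le1/q$ and $d-2\le d'\le d$, we have $(1-ja)^{d'}=(1+o_q(1))q^{-2j}$ for $j\le3$. By the Bonferroni inequalities, the list of $d'$ messages satisfies
\begin{equation}\label{eq:lists}
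\Pb(|L|=1)=\frac{1+o_q(1)}q,\qquad\Pb(|L|\ge2)=\frac{1+o_q(1)}{2q^2}.
\end{equation}
The intermediate value theorem now gives $\theta$.

For this $\theta$, the list of $d-1$ messages is a singleton with probability $qaN_{d-1}$. Hence $N_d=(1-qa^2)N_{d-1}$. Differentiating the law of one message at a time gives $N_d'=-d\cdot qaN_{d-1}$, so $\Sigma_{d,q}'(a)=0$. Finally,
\[
N_d=q(1-a)^d\Big(1-\frac{1+o_q(1)}{2q}\Big),\qquad (1-a)^2=\Big(1-\frac1q\Big)(1-qa^2)+\frac{\theta^2}q,\qquad\Phi=\frac{\gamma+o_q(1)}{2q},
\]
which gives \eqref{eq:Sigmasize}.
\end{proof}

By \eqref{eq:Sigmasize}, $d_q\le\lceil(2q-1)\log q\rceil$. From now on we assume $d<d_q$, so that $0<\gamma<2$ and $\Sigma\ge0$, and we fix $a$ as in Lemma \ref{lem:fixed}.

Let $\nu$ be the law $\pi^{\otimes d}$ conditioned on $L\ne\emptyset$. By the choice of $\theta$, each state $e_i$ has under $\nu$ the symmetric law
\[
\mu(x,y)=\frac{\pi(x)\pi(y)}{1-qa^2},\qquad(x,y)\in\mc E,
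\]
and $H(\nu)-\frac d2H(\mu)=\Sigma$.

Suppose that a colour occurs on average $\rho\ge1$ times among some independent messages. By the Chernoff bound,
\begin{equation}\label{eq:occupancy}
\Pb(\text{it occurs at most once})\le\rho e^{1-\rho}.
\end{equation}
For several colours, the probability that all these events hold is at most the product of their probabilities, by negative association \cite{DR}. So $j$ given colours all lie in $A$ with $\nu$-probability at most $2(Cq^{-2}\log q)^j$. They all lie in $L$ with probability at most $2q(2q^{-2})^j$. Together with \eqref{eq:lists}, this gives
\begin{equation}\label{eq:basic}
\begin{gathered}
\nu(z=*)=\frac{1+o_q(1)}{2q},\qquad \nu(z=*,\,c\in L)\le \frac C{q^2},\qquad\nu(c\in T)\le\frac{C\log q}{q^2},\\
\E_\nu|T|^2\le\frac{C\log q}q,\qquad\nu(|T|\ge q/3)\le e^{-q}.
\end{gathered}
\end{equation}

\subsection{Excluding a tie}\label{sec:tie}

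\begin{lemma}\label{lem:tie}
We have $\Sigma>0$.
\end{lemma}

\begin{proof}
Suppose that $\Sigma=0$. Since $a\ne0$ is a critical point of $\Sigma_{d,q}$, the number $1/a$ is then a multiple root of
\[
f(x)=\big(x^dN_d(1/x)\big)^2-(x^2-q)^d\in\Z[x].
\]
The sum $\sum_{i=0}^q(-1)^{q-i}\binom qi i^j$ counts surjections from $[j]$ to $[q]$. It therefore vanishes for $j<q$, and it is always divisible by $q!$. Expanding \eqref{eq:Sigma}, we find that $x^dN_d(1/x)=x^d+q!\,g(x)$, where $g\in\Z[x]$ has degree at most $d-q$. As $q\ge3$, the polynomial $f$ has degree $2d-2$ and leading coefficient $dq$.

The product of the primes up to $q$ grows exponentially in $q$, so some prime $p\le q$ does not divide $2dq$. Modulo $p$, the polynomial $f$ keeps its degree and becomes $x^{2d}-(x^2-q)^d$. In the algebraic closure of $\mathbb F_p$, a multiple root $x$ of this polynomial is non-zero and satisfies
\[
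x^{2d}=(x^2-q)^d\quad\text{and}\quad x^{2d-2}=(x^2-q)^{d-1}.
\]
Dividing these equations gives $q=0$ in $\mathbb F_p$, which is false. So the discriminant of $f$ is not divisible by $p$. In particular it is not zero, a contradiction.
\end{proof}

\subsection{Selection of good covers}\label{sec:good}

The \emph{profile} of an assignment of stars is the vector $m=(m_e)_{e\in\mc E}$ which counts the half-edges in each state. For a cover, $m_e=m_{\bar e}$ and $m_{(*,*)}$ is even. Given such an $m$, we consider three ways of producing it at random.
\begin{itemize}
\item $P_{\rm s}(m)$ is its probability when the $n$ stars are independent with law $\nu$.
\item $P_{\rm h}(m)$ is its probability when the $dn$ half-edges have independent states with law $\mu$.
\item $P_{\rm e}(m)$ is its probability when $dn/2$ edges independently get states $(e,\bar e)$, where $e$ has law $\mu$.
\end{itemize}
There are $P_{\rm s}(m)e^{\Sigma n}\prod_e\mu(e)^{-m_e/2}$ assignments of stars with profile $m$. By symmetry, each of them is a cover with probability equal to the proportion of assignments of states with profile $m$ which fit a fixed pairing. This proportion is $\prod_e\mu(e)^{m_e/2}P_{\rm e}(m)/P_{\rm h}(m)$. Hence the expected number of covers with profile $m$ is exactly
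\begin{equation}\label{eq:first}
e^{\Sigma n}\,\frac{P_{\rm s}(m)P_{\rm e}(m)}{P_{\rm h}(m)} .
\end{equation}
An ordered pair of covers assigns a \emph{double star} to each vertex, and has a \emph{joint profile} indexed by $\mc E^2$. Formula \eqref{eq:first} also holds for pairs, with $\nu\otimes\nu$, $\mu\otimes\mu$ and $2\Sigma$.

Define the Markov kernel $K(e,f)=\nu(e_2=f\mid e_1=e)$, and let $S$ be the permutation matrix of $e\mapsto\bar e$. Both are self-adjoint on $L^2(\mu)$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:linear}
\textup{(a)} The differences between profiles of single stars generate the group of all vectors in $\Z^{\mc E}$ with sum zero. The same holds for double stars and $\Z^{\mc E^2}$.

\textup{(b)} The eigenvalue $1$ of $KS$ is simple, and all other eigenvalues have modulus at most $Cq^{-2/3}$.
\end{lemma}

Fix a vector $m^0=dn\mu+O(1)$ of integers with sum $dn$, with $m^0_e=m^0_{\bar e}$ and $m^0_{(*,*)}$ even. A cover is \emph{balanced} if it has profile $m^0$ and each star $y$ occurs $\nu(y)n\pm n^{2/3}$ times. Let $Z_0$ be the number of balanced covers. By Lemma \ref{lem:linear}(a) and the local limit theorem \cite{BR}, $P_{\rm s}(m^0)\ge n^{-O(1)}$. The Chernoff bound and \eqref{eq:first} give
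\begin{equation}\label{eq:Z0}
\E Z_0\sim e^{\Sigma n}\,\frac{P_{\rm s}(m^0)P_{\rm e}(m^0)}{P_{\rm h}(m^0)}=e^{\Sigma n+O(\log n)}.
\end{equation}
The \emph{planted model} is the uniform distribution on pairs consisting of a pairing and a balanced cover of it. To generate it, take independent stars with law $\nu$, condition on the two requirements above, and pair half-edges with reverse states uniformly at random.

A set $U$ of frozen vertices is \emph{closed} if each $v\in U$ has a colour $c_v\ne z_v$ such that every half-edge at $v$ which receives $c_v$ leads to $U$. A cover is \emph{rigid} if every closed set with at most $\delta n/q$ vertices of each colour has at most $\sqrt n$ vertices. Rigidity plays the role of the bound on cluster sizes in \cite{CV}.

\begin{lemma}\label{lem:rigid}
In the planted model, the cover is whp rigid.
\end{lemma}

\begin{proof}
Fix integers $u_c\le\delta n/q$ with sum $u>\sqrt n$. Put $\xi_c=qu_c/n$, $\xi=\sum_c\xi_c$ and $\kappa=\lceil\log q\rceil$. Suppose that $U$ is closed and has $u_c$ vertices of colour $c$. For $v\in U$, mark all the half-edges at $v$ which receive $c_v$, or $\kappa$ of them if there are more. Let $j_v\ge1$ be the number marked.

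A \emph{witness} specifies $U$, the values $z_v$ and $c_v$, the marked half-edges and their partners. A marked half-edge has state $(z_v,c_v)$ if $j_v\ge2$. It has state $(*,c_v)$ if $j_v=1$, and then its partner is unmarked. A witness uses at most $2\kappa\delta n/q$ edges of any state $(c,c')$. By \eqref{eq:basic}, it uses at most $Cnq^{-2}\log q$ edges of any state $(*,c)$. Both numbers are less than half of the corresponding $m^0_e$.

At the cost of a factor $n^{O(1)}$, we may treat the stars as independent. Outside the half-edges of the witness, the colour $z_v$ does not occur at $v$, and neither does $c_v$ if $j_v<\kappa$. So the star at $v$ fits the witness with probability at most
\[
2q^{-3}\prod_i2\pi(y_i)\quad\text{if }j_v<\kappa,\qquad\text{and}\qquad 2q^{-1}\prod_i2\pi(y_i)\quad\text{if }j_v=\kappa,
\]
where the products run over the half-edges of the witness at $v$. Given the stars and the earlier edges, an edge of the witness with state $e$ is present with probability at most $2/m^0_e$. Combined with its two factors $2\pi(y_i)$, each edge contributes at most $C/(dn)$.

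We now sum over the partners. A marked half-edge receiving $c$ has at most $du_c$ possible unmarked partners, which gives a factor $C\xi_c/q$. Next, suppose that $k$ edges between the colours $c$ and $c'$ are marked at both ends. Then $k\le\kappa\sqrt{u_cu_{c'}}$, and their half-edges can be paired in $k!\le k^k$ ways. Each such edge thus contributes at most $C\sqrt{\xi_c\xi_{c'}}/q^2$, which we split between its two ends. Altogether, a marked half-edge receiving $c$ contributes at most $C\sqrt{\xi_c}/q$, and at most $C\xi_c/q$ if $j_v=1$.

Summing over $c_v$ and over the marked positions, each vertex of $U$ contributes at most
\[
\sum_c\bigg[\frac2{q^3}\Big(C\xi_c\log q+\sum_{j\ge2}\frac{(C\sqrt{\xi_c}\log q)^j}{j!}\Big)+\frac2q\,\frac{(C\sqrt{\xi_c}\log q)^\kappa}{\kappa!}\bigg]\le\xi q^{-5/2},
\]
since $\xi_c\le\delta$ and $\delta$ is small. There are at most $(en/u)^uq^u=(eq^2/\xi)^u$ choices for $U$ with its colours. So a witness exists with probability at most $n^{O(1)}(eq^{-1/2})^u$. There are only polynomially many vectors $(u_c)$.
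\end{proof}

The \emph{conflict graph} $F$ of a cover consists of the free vertices and those edges between them whose ends have intersecting lists. A \emph{completion} of a cover is a $q$-colouring $\sigma$ with $\sigma(v)\in L_v$ for all $v$. By \eqref{eq:proper}, only the edges of $F$ restrict such a choice.

We call a cover \emph{good} if it is balanced and rigid, and $F$ is a forest with at most $nq^{-3/2}$ edges. Let $Z$ be the number of good covers. A tree can be coloured in at least two ways from lists of size at least two. So by \eqref{eq:basic},
\begin{equation}\label{eq:completions}
\text{a good cover has at least $2^{(1-o_q(1))n/(2q)}$ completions.}
\end{equation}

Consider sequences $y^1,\dots,y^\ell$ of stars in which $e_2(y^j)$ is the reverse of $e_1(y^{j+1})$ for all $j$ modulo $\ell$. Give each the weight $\prod_j\nu(y^j)/\mu(e_1(y^j))$. The total weight is $\tr(KS)^\ell$. Let $b_\ell$ be the weight of those sequences in which all stars are free and cyclically consecutive lists intersect, and put
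\[
t_\ell=\tr(KS)^\ell-b_\ell .
\]
Sequences of frozen stars show that $t_\ell>0$ for $\ell\ge2$.

\begin{lemma}\label{lem:first}
The series $\sum\lambda_\ell b_\ell$ and $\sum\lambda_\ell(t_\ell-1)^2$ converge, \eqref{eq:ssc1} holds, and
\[
\E Z\sim\exp\Big(-\sum_\ell\lambda_\ell b_\ell\Big)\E Z_0 .
\]
\end{lemma}

\begin{proof}
We work in the planted model and condition on the stars. To build a rooted oriented $\ell$-cycle, we choose $\ell$ vertices, each with an entering and a leaving half-edge. After renumbering these half-edges as $1$ and $2$, the star $y$ arises from $(1+o(1))nd(d-1)\nu(y)$ choices. Each required edge of state $e$ is present with probability $(1+o(1))/(dn\mu(e))$. The same count applies to any fixed collection of disjoint cycles. Collections of intersecting cycles contribute $O(1/n)$, as they have more edges than vertices. So the numbers of $\ell$-cycles which do and do not lie in $F$ converge, jointly and with all moments, to independent Poisson variables with means $\lambda_\ell b_\ell$ and $\lambda_\ell t_\ell$.

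It remains to control the size and the long cycles of $F$. The edges between free vertices are exactly those of state $(*,*)$. Under $\nu$ conditioned on $e_1=(*,*)$, let $W$ be the number of other half-edges which receive $*$. Counting ordered pairs of absent colours and using \eqref{eq:lists}, we get
\[
\E|L|^2\le C,\qquad\E\big[|L|^2W\big]\le Cd\theta\le C\log q .
\]
Given $|L|$ and $W$, the list $L$ is uniformly distributed. It therefore meets a given list $L'$ with probability at most $|L||L'|/q$.

It follows that $F$ has at most $Cnq^{-2}\log q$ edges in expectation. By Azuma's inequality for random pairings, it whp has at most $nq^{-3/2}$ edges. Similarly, for $\ell\le\lceil\log n\rceil+1$, the expected number of $\ell$-cycles in $F$ is at most $q(Cq^{-1}\log q)^\ell$. The expected number of paths with $\ell$ inner vertices is at most $dn$ times this. Hence $\sum\lambda_\ell b_\ell<\infty$, and the probability that $F$ has a cycle longer than $\ell$ tends to $0$ as $n\to\infty$ and then $\ell\to\infty$.

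By Lemma \ref{lem:rigid}, being good is therefore approximated arbitrarily well by the absence of short cycles in $F$. As all moments of the $X_\ell$ are bounded, this gives \eqref{eq:ssc1} and the formula for $\E Z$. The second series converges by Lemma \ref{lem:linear}(b), because $dq^{-4/3}=o_q(1)$.
\end{proof}

\subsection{Strongly correlated pairs}\label{sec:correlated}

For two good covers $\zeta,\zeta'$, let $n_{cc'}$ count the vertices frozen to $c$ in $\zeta$ and to $c'$ in $\zeta'$. The pair is \emph{diffuse} if $n_{cc'}\le\delta n/q$ for all $c,c'$. It is \emph{close} if, after a permutation of the colours of $\zeta'$, we have $n_{cc}\ge(1-\delta)n/q$ for all $c$.

\begin{lemma}\label{lem:close}
In any pairing, a good cover is close to at most $e^{o(n)}$ good covers.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'$ be close, and apply the permutation, for which there are $q!$ choices. Let $U$ be the set of vertices $v$ with $z_v\ne*$ and $z'_v\ne z_v$. If $v\in U$, then $L'_v$ contains a colour $c\ne z_v$. Applying \eqref{eq:proper} to $\zeta'$ shows that every neighbour which sends $c$ to $v$ in $\zeta$ belongs to $U$. So $U$ is closed in $\zeta$. Fewer than $n/q$ vertices are frozen to any one colour, so $U$ has at most $\delta n/q$ vertices of each colour. By rigidity, $|U|\le\sqrt n$. The same holds with $\zeta$ and $\zeta'$ exchanged. This leaves $e^{o(n)}$ possibilities for $(z'_v)_v$.

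Now consider any two good covers $\zeta,\zeta'$ with $z_v=z'_v$ for all $v$. Let $Y$ be the set of half-edges which send a colour in $\zeta$ and $*$ in $\zeta'$. Take $h\in Y$, leading from $u$ to $v$. In $\zeta'$, it is the only half-edge at $u$ which receives $z_v$. In $\zeta$, some other half-edge at $u$ receives $z_v$, so the partner $h^+$ of that half-edge is in $Y$.

The half-edge $h^+$ determines $u$ and $z_v$, and hence $h$. So $h\mapsto h^+$ is a bijection of $Y$. In particular $h$ is itself an image, which means that $v$ also carries an element of $Y$. Thus the vertices carrying elements of $Y$ form a closed set in $\zeta'$. They all have $A'\ne\emptyset$, so by \eqref{eq:basic} there are at most $\delta n/q$ of each colour. Hence $|Y|\le d\sqrt n$. By symmetry, the two covers differ in at most $2d\sqrt n$ messages.
\end{proof}

For a $q\times q$ matrix $\rho$ with non-negative entries which sum to $1$, let
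\[
f(\rho)=H(\rho)+\frac d2\log\Big(1-\frac2q+\sum_{i,j}\rho_{ij}^2\Big).
\]
This function was analysed in \cite{AN,CV}. We need the following statement, which is proved in the appendix by treating the rows separately, as in \cite{AN}.

\begin{lemma}\label{lem:overlap}
Fix $0<\epsilon<\frac1{100}$ and let $q$ be large. Suppose that all row and column sums of $\rho$ are $(1+O_q(1/q))/q$, and that $f(\rho)\ge2\Phi-1/(2q)$. Rescale each row to have sum $1$. Then either all entries are at most $\epsilon$, or every row has an entry of at least $1-\epsilon$.
\end{lemma}

\begin{lemma}\label{lem:nondiffuse}
The expected number of pairs of good covers which are not diffuse is $o((\E Z)^2)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:close}, close pairs contribute $e^{o(n)}\E Z$. This is $o((\E Z)^2)$ because $\Sigma>0$.

The \emph{overlap} $\rho$ of two colourings $\sigma,\sigma'$ is the law of $(\sigma(v),\sigma'(v))$ for a uniform vertex $v$. Let $\omega$ be the joint law of these pairs at the two ends of a uniform oriented edge. By Stirling's formula, the expected number of pairs with given $\rho$ and $\omega$ is at most $n^{O(1)}\exp(nH(\rho)-\frac{dn}2D(\omega))$, where the reference law is $\rho\otimes\rho$. Since both colourings are proper, $\omega$ is supported on a set of $\rho\otimes\rho$-measure at most $1-2/q+\sum\rho_{ij}^2$. So the expected number of pairs of colourings with overlap $\rho$ is at most $n^{O(1)}e^{nf(\rho)}$.

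Take a pair of good covers which is neither close nor diffuse, and any two completions. By \eqref{eq:basic}, each of their colour classes has $(1+O_q(1/q))n/q$ vertices, of which $O_q(n/q^2)$ are free. Lemma \ref{lem:overlap} with $\epsilon=\delta/2$ shows that their overlap satisfies $f(\rho)<2\Phi-1/(2q)$.

Two good covers with a common completion are close. So each colouring completes at most $e^{o(n)}$ good covers. By \eqref{eq:completions} and \eqref{eq:Sigmasize}, the expected number of pairs which are neither close nor diffuse is at most
\[
\exp\Big(n\Big[2\Phi-\frac1{2q}-\frac{\log2-o_q(1)}q\Big]\Big)=\exp\Big(n\Big[2\Sigma-\frac{\log2-\frac12-o_q(1)}q\Big]\Big).
\]
This is $o((\E Z)^2)$ since $\log2>\frac12$.
\end{proof}

\subsection{An entropy inequality for diffuse pairs}\label{sec:diffuse}

Bold letters denote pairs: $\by=(y,y')$ is a double star, $\bL=(\Lambda,\Lambda')$ is its pair of labels, and $\be=(e_1,e_1')$ is the pair of states of its first half-edge. The reference law of $\by$ is $\nu\otimes\nu$. As in \cite{BBS}, the second moment leads to a comparison between the entropy of a star and that of an edge.

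\begin{lemma}\label{lem:entropy}
Let $P$ be a law of $\by$ which is invariant under permutations of the $d$ half-edges and has both marginals equal to $\nu$. Suppose that $\be$ has the same law as its reverse, and that $P(z=c,z'=c')\le\delta/q$ for all colours $c,c'$. Then
\[
\Gamma:=D(\by)-\frac d2D(\be)>0
\]
unless $P=\nu\otimes\nu$.
\end{lemma}

The idea is that, given its label, a star is nearly a sequence of independent messages. Relative entropy with respect to a product law is superadditive, and the next lemma shows how little of this is lost. Its proof is in the appendix. Part (a) is related to the inequality of Carlen, Lieb and Loss \cite{CLL} for permutations.

Let $\iota:A\to[d]$ record the positions of the special half-edges. Put $s_i=y_i$ if $i$ is special, and $s_i=0$ otherwise.

\begin{lemma}\label{lem:subadd}
Fix a label $\Lambda$.

\textup{(a)} With reference law $\nu(\,\cdot\mid\Lambda)$, every law of $\iota$ satisfies $D(\iota)\ge\frac34\sum_iD(s_i)$.

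\textup{(b)} Fix $\iota$ as well. With reference law $\nu(\,\cdot\mid\Lambda,\iota)$, every law of $y$ satisfies $D(y)\ge(1-q^{-3/2})\sum_iD(y_i)$.

\textup{(c)} Under $\nu(\,\cdot\mid\Lambda,\iota)$, the law of a non-special $y_i$ depends only on $\Lambda$. Up to factors $1+O_q(q^{-1}\log q)$, it equals $\pi$ conditioned to avoid $L\cup A$.
\end{lemma}

Inequalities of the form $D(Y)\ge b\sum_iD(Y_i)$ pass to the product of two reference laws. Indeed, the chain rule and convexity give
\begin{equation}\label{eq:tensor}
D(Y,Y')=D(Y)+D(Y'\mid Y)\ge b\sum_i\big(D(Y_i)+D(Y'_i\mid Y)\big)\ge b\sum_iD(Y_i,Y_i').
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
Let $\bs=(s_1,s_1')$, and put
\[
I=D(\bL),\qquad V=D(\bs\mid\bL),\qquad J=D(\be\mid\bL,\bs),\qquad W=D(\bL\mid\be).
\]
The messages sent by the first half-edge are determined by $(\bL,\bs)$. We reveal the labels, then the special positions, and then the remaining messages. By Lemma \ref{lem:subadd}, \eqref{eq:tensor} and convexity,
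\[
D(\by)\ge I+\tfrac34dV+(1-q^{-3/2})dJ .
\]
Since $\bs$ is a function of $(\bL,\be)$, we also have $D(\be)+W=D(\bL,\be)=I+V+J$. Therefore
\begin{equation}\label{eq:Gamma}
\Gamma\ge I+\frac d4V-\frac d2I+\Big(\frac12-q^{-3/2}\Big)d\,(J+W).
\end{equation}

To bound $J+W$ from below, we attach a neighbour to the first half-edge. Given $\by$, draw another double star from $P$, conditioned on its first pair of states being the reverse of $\be$. Let $\tilde\bL$ be its pair of labels, which has the same law as $\bL$. Extend the reference law in the same way. Under both laws, $\tilde\bL$ and $\by$ are independent given $\be$. Hence
\[
J+W=D(\be,\tilde\bL\mid\bL,\bs)\ge D(\tilde\bL\mid\bL,\bs).
\]
Let $r$ be the density of the law of $\bL$ with respect to its reference law, and let $R=\E_0[r(\tilde\bL)\mid\bL,\bs]$. Applying \eqref{eq:var} conditionally with $f=\log r$ gives $J+W\ge I-\E\log R$. A second application, to $\bs$ given $\bL$ and with $f=2\log R$, gives
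\[
\E\log R\le\frac V2+\frac12\E\log\E_0[R^2\mid\bL]\le\frac V2+Q_1+\frac{Q_2}2,
\]
where
\[
Q_1=\E\,\E_0[R-1\mid\bL],\qquad Q_2=\E\,\E_0[(R-1)^2\mid\bL].
\]

\begin{claim*}
We have $d(|Q_1|+Q_2)\le(C\delta+o_q(1))I$.
\end{claim*}

Assuming the claim, \eqref{eq:Gamma} gives $\Gamma\ge I/2+dq^{-3/2}V/2$. So if $\Gamma\le0$, then $I=V=0$. Now \eqref{eq:Gamma} forces $J=W=0$, and so $D(\be)=0$. Hence $D(\by)=\Gamma\le0$, which means that $P=\nu\otimes\nu$.
\end{proof}

\begin{proof}[Proof of the claim]
Let $p$ be the law of a label under $\nu$, let $M$ be the law of $\bL$ under $P$, and put $h=M-p\otimes p$. For a single star and its neighbour, define
\[
k(\Lambda,s;\tilde\Lambda)=\sum_{e\in\mc E}\frac{\nu(e_1=e\mid\Lambda,s_1=s)\,\nu(e_1=\bar e\mid\tilde\Lambda)}{\mu(e)}-1 .
\]
Then $1+k$ is the density, with respect to $p$, of the reference law of $\tilde\Lambda$ given $(\Lambda,s)$. Let $\bar k(\Lambda;\tilde\Lambda)$ be the average of $k$ over $s$ under $\nu(\,\cdot\mid\Lambda)$. Both marginals of $h$ vanish, and $\sum_\Lambda p(\Lambda)\bar k(\Lambda;\tilde\Lambda)=0$. Hence
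\begin{align}
R-1&=\sum_{\tilde\bL}h(\tilde\bL)\,k(\Lambda,s;\tilde\Lambda)\,k(\Lambda',s';\tilde\Lambda'),\label{eq:R}\\
Q_1&=\sum_{\bL,\tilde\bL}h(\bL)h(\tilde\bL)\,\bar k(\Lambda;\tilde\Lambda)\,\bar k(\Lambda';\tilde\Lambda').\label{eq:Q1}
\end{align}

\emph{Bounds on $h$.} Let $\alpha=\sum|h|$. Let $\alpha_c$, $\beta_c$ and $\alpha_{cc'}$ be the sums of $|h|$ over the events $\{z=c\}$, $\{c\in T\}$ and $\{z=c,z'=c'\}$, and put $\alpha_*=\beta_*=0$. Write $I=\sum(p\otimes p)\varphi(r)$. Term by term, we have $h^2/(M+p\otimes p)\le2(p\otimes p)\varphi(r)$. The Cauchy--Schwarz inequality and \eqref{eq:basic} now give
\begin{equation}\label{eq:alpha}
\alpha^2\le4I,\qquad\sum_c\alpha_c^2\le\frac{4I}q,\qquad\sum_c\beta_c^2\le\frac{4I\,\E_\nu|T|^2}q\le\frac{CI\log q}{q^2}.
\end{equation}
For the last bound, apply Cauchy--Schwarz with the weights $1/|T|$ and $|T|$. The same bounds hold for the second star.

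Let $I_{cc'}$ be the part of $I$ coming from $\{z=c,z'=c'\}$. The terms of $\alpha_{cc'}$ with $r\le\sqrt q$ sum to at most $(Cq^{-3/2}I_{cc'})^{1/2}$, again by Cauchy--Schwarz. The other terms sum to at most $3I_{cc'}/\log q$. By hypothesis, they also sum to at most $\delta/q$. Thus
\begin{equation}\label{eq:alphacc}
d\sum_{c,c'}\alpha_{cc'}^2\le(C\delta+o_q(1))I .
\end{equation}

\emph{Bounds on $k$.} We always have $|k|\le1/\min\mu\le Cq^2$. By \eqref{eq:basic} and Cauchy--Schwarz, the terms in which some label has $|T|\ge q/3$ contribute at most $e^{-q/3}I$ to the estimates below. We omit these terms from now on.

Suppose first that $s=0$, so that the half-edge sends $z$. If the neighbour's half-edge is not special, then $e=(z,\tilde z)$. By Lemma \ref{lem:subadd}(c), this case contributes
\[
\one\{\tilde z\notin L\cup A\}\,\one\{z\notin\tilde L\cup\tilde A\}\Big(1+O_q\Big(\frac{\log q+|T|+|\tilde T|}q\Big)\Big)
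\]
to $1+k$. If the neighbour's half-edge is special, then $e=(z,*)$ and $z\in\tilde A$, and the contribution is at most $Cq/d$. So
\begin{equation}\label{eq:k0}
|k(\Lambda,0;\tilde\Lambda)|\le C(k_0+k_1+k_2)\le C,
\end{equation}
where
\[
k_0=\one\{z=\tilde z\ne*\},\qquad k_1=\frac{\log q}q,\qquad k_2=\one\{\tilde z\in T\}+\one\{z\in\tilde T\}+\frac{|T|+|\tilde T|}q .
\]
If $s=c$ is a colour, then $e=(*,c)$, and
\begin{equation}\label{eq:kc}
|k(\Lambda,c;\tilde\Lambda)|\le1+Cq\,\one\{\tilde z=c\}.
\end{equation}
Given $\Lambda$, each value $s\in A$ has probability $1/d$. It follows that $\bar k$ also satisfies \eqref{eq:k0}.

\emph{The term $Q_1$.} Sum $k_0$, $k_1$ and $k_2$ against $|h(\bL)h(\tilde\bL)|$. By \eqref{eq:alpha}, the results are
\[
\sum_c\alpha_c^2\le\frac{4I}q,\qquad\frac{\alpha^2\log q}q\le\frac{4I\log q}q,\qquad2\sum_c\alpha_c\beta_c+\frac{2\alpha}q\sum_c\beta_c\le\frac{CI\log q}{q^{3/2}} .
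\]
With primes for the second star, the product of the kernels in \eqref{eq:Q1} has modulus at most $C\big(k_0k_0'+k_1(k_0+k_0'+k_1)+k_2+k_2'\big)$. Hence $|Q_1|\le C\sum\alpha_{cc'}^2+q^{-4/3}I$.

\emph{The term $Q_2$.} If $s=s'=0$, we bound the second kernel in \eqref{eq:R} by $C$ and get
\[
|R-1|\le C\Big(\alpha_z+\beta_z+\sum_{c\in T}\alpha_c+\frac{\log q+|T|}q\sqrt I\Big).
\]
By \eqref{eq:basic} and \eqref{eq:alpha}, this has mean square at most $q^{-3/2}I$.

If $s=c\ne0$ and $s'=0$, then $|R-1|\le C(\alpha+q\alpha_c)$ by \eqref{eq:kc}. The event $s=c$ has probability $\nu(c\in A)/d\le Cq^{-3}$. So these terms contribute at most $Cq^{-2}I$, as do those with the two stars exchanged.

If $s=c$ and $s'=c'$ are both colours, we get the terms just treated and one further term $Cq^2\alpha_{cc'}$. In $Q_2$ the pair $\bs$ is drawn from the reference law given $\bL$, so this event has probability at most $\nu(c\in A)/d^2\le Cq^{-4}$. Altogether, $Q_2\le C\sum\alpha_{cc'}^2+q^{-4/3}I$. The claim now follows from \eqref{eq:alphacc}.
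\end{proof}

\subsection{Finishing the proof}\label{sec:finish}

We first count the pairs whose joint profile is near $dn\,\mu\otimes\mu$.

\begin{lemma}\label{lem:central}
Let $\eta=\eta(q,d)>0$ be small enough. The expected number of pairs of covers, each with profile $m^0$, whose joint profile is within distance $\eta n$ of $dn\,\mu\otimes\mu$ is
\[
(1+o(1))(\E Z_0)^2\exp\Big(\sum_\ell\lambda_\ell(t_\ell+b_\ell-1)^2\Big).
\]
Joint profiles at distance between $n^{3/5}$ and $\eta n$ contribute $o((\E Z_0)^2)$.
\end{lemma}

\begin{proof}
Write a joint profile as $(\mu\otimes\mu)(dn+\sqrt{dn}\,g)$. Let $\mc H_1$ be the space of functions with mean zero in $L^2(\mu)$. Put $\mc H=\mc H_1\otimes\mc H_1$, $\mathbf K=K\otimes K$ and $\mathbf S=S\otimes S$. Up to a shift of size $O(n^{-1/2})$, the admissible vectors $g$ form a lattice of full rank and mesh $O(n^{-1/2})$ in $\mc H^+=\{g\in\mc H:\mathbf Sg=g\}$.

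Under the pair versions of $P_{\rm s}$, $P_{\rm h}$ and $P_{\rm e}$, the covariance of $g$ on functions with mean zero is
\[
\mathbf B=1+(d-1)\mathbf K,\qquad 1\qquad\text{and}\qquad1+\mathbf S,
\]
respectively. By Lemma \ref{lem:linear}(a), $\mathbf B$ is positive definite, and $P_{\rm s}$ and $P_{\rm h}$ live on the same lattice. For bounded $g$, the local limit theorem gives
\[
\frac{P_{\rm s}}{P_{\rm h}}\sim(\det\mathbf B)^{-1/2}\exp\Big(-\frac12\langle g,(\mathbf B^{-1}-1)g\rangle\Big).
\]
The operator $\mathbf B$ preserves $\mc H$ and the two copies $\mc H_1\otimes1$ and $1\otimes\mc H_1$ of $\mc H_1$. Its determinants on these copies account for the factor $(P_{\rm s}(m^0)/P_{\rm h}(m^0))^2$ in $(\E Z_0)^2$. Under the pair version of $P_{\rm e}$, both profiles equal $m^0$ with probability $P_{\rm e}(m^0)^2$. Conditional on this, Stirling's formula shows that $g$ converges to a Gaussian vector $G$ in $\mc H^+$ with covariance $1+\mathbf S$. From now on, restrict all operators to $\mc H$. By \eqref{eq:first} and \eqref{eq:Z0}, and subject to a tail bound, our expectation divided by $(\E Z_0)^2$ tends to
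\begin{equation}\label{eq:gauss}
(\det\mathbf B)^{-1/2}\,\E\exp\Big(-\frac12\langle G,(\mathbf B^{-1}-1)G\rangle\Big).
\end{equation}

For $0\le u\le1$, the operator $\mathbf B_u=1+u(d-1)\mathbf K$ is positive definite, and
\[
\mathbf B_u\big(1+(\mathbf B_u^{-1}-1)(1+\mathbf S)\big)=1-u(d-1)\mathbf{KS}.
\]
The right-hand side is invertible by Lemma \ref{lem:linear}(b). So the quadratic form $\langle g,(\mathbf B_u^{-1}-\frac12)g\rangle$ on $\mc H^+$ is never degenerate. It is positive definite at $u=0$, and hence also at $u=1$. Therefore \eqref{eq:gauss} is finite and equals
\[
\det\big(1-(d-1)\mathbf{KS}\big)^{-1/2}=\exp\Big(\sum_\ell\lambda_\ell\big(\tr(KS)^\ell-1\big)^2\Big).
\]

For the tail bound, apply the local limit theorem after exponential tilting. Uniformly within distance $\eta n$, it shows that the pair version of \eqref{eq:first} is within a constant factor of a fixed power of $n$ times $\exp(n\psi(g/\sqrt n))$, where $\psi$ is smooth. The function $\psi$ is stationary at $0$, and we have just seen that its Hessian is negative definite on $\mc H^+$. For small $\eta$, the terms therefore decay like $\exp(-\Omega(\|g\|^2))$.
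\end{proof}

Now consider diffuse pairs of good covers whose joint profile is at distance more than $\eta n$ from $dn\,\mu\otimes\mu$. Let $P$ be the empirical law of their double stars, averaged over permutations of the half-edges. Averaging can only increase entropy. So by Stirling's formula, the expected number of pairs with a given $P$ is at most
\[
n^{O(1)}\exp\Big(n\Big[H(\by)-\frac d2H(\be)\Big]\Big).
\]
Any limit of such laws $P$ satisfies the hypotheses of Lemma \ref{lem:entropy} and differs from $\nu\otimes\nu$. For the limit, the expression in square brackets is $2\Sigma-\Gamma<2\Sigma$. There are polynomially many choices of $P$, so by compactness these pairs contribute $o((\E Z)^2)$.

By Lemmas \ref{lem:nondiffuse} and \ref{lem:central}, only joint profiles within distance $n^{3/5}$ of $dn\,\mu\otimes\mu$ remain. Fix one, and choose uniformly a pairing together with a pair of covers with this joint profile. The double stars are independent with law $\nu\otimes\nu$, conditioned on an event of probability $\exp(-O(n^{1/5}))$. So whp their empirical law is $\nu\otimes\nu+o(1)$.

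The cycle count in the proof of Lemma \ref{lem:first} now applies to double stars, and the weights factorise. All sequences of length $\ell$ together have weight $(t_\ell+b_\ell)^2$. Those which give a cycle in neither conflict graph have weight $t_\ell^2$. Hence the probability that both conflict graphs are forests is at most
\[
\exp\Big(-\sum_\ell\lambda_\ell\big[(t_\ell+b_\ell)^2-t_\ell^2\big]\Big)+o(1).
\]
Together with Lemmas \ref{lem:first} and \ref{lem:central}, this gives
\begin{align*}
\frac{\E Z^2}{(\E Z)^2}&\le\exp\Big(\sum_\ell\lambda_\ell\big[(t_\ell+b_\ell-1)^2-(t_\ell+b_\ell)^2+t_\ell^2+2b_\ell\big]\Big)+o(1)\\
&=\exp\Big(\sum_\ell\lambda_\ell(t_\ell-1)^2\Big)+o(1),
\end{align*}
which is \eqref{eq:ssc2}.

Since $t_\ell>0$ for $\ell\ge2$, Theorem \ref{thm:ssc} shows that a good cover exists whp, conditional on the absence of loops. The same then holds conditional on the multigraph being simple. By \eqref{eq:completions}, $G_{n,d}$ is whp $q$-colourable.

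Finally, let $q(d)=\min\{q\ge3:d<d_q\}$. The numbers $d_q$ tend to infinity by Theorems \ref{thm:CEH} and \ref{thm:ACG}. Each is finite, because $\Sigma_{d,q}(1/q)\le\Phi$, which is negative for large $d$. So $q(d)$ is well defined and tends to infinity with $d$. For large $d$, we have shown that whp $\chi(G_{n,d})\le q(d)$. As $d\ge d_{q(d)-1}$, Theorem \ref{thm:ACG} gives the matching lower bound. \qed

\section{Remarks and open questions}

\begin{itemize}
\item The proof needs $q$ to be large, and we have not computed a value for $q_0$. Does the formula in Theorem \ref{thm:main} hold for every $d\ge3$? Since $d_3=6$ (see \cite{ACG}), this would include the statement that $G_{n,5}$ is whp $3$-colourable. In \cite{DKKKPW} that statement is proved subject to a numerical hypothesis.

\item The argument of Lemma \ref{lem:tie} is not asymptotic. Whenever some prime $p\le q$ does not divide $2dq$, it shows that $\Sigma_{d,q}$ vanishes at none of its non-zero critical points.

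\item We have kept $d$ fixed. How fast may $d=d(n)$ grow before some sequence of degrees needs two values? At the other extreme, is $\chi(G_{n,d})$ for $d=\lfloor n/2\rfloor$ spread over polynomially many values, as $\chi(G_{n,1/2})$ is in \cite{Heckel,HR}?
\end{itemize}

\section*{Appendix}

\subsubsection*{Proof of Lemma \ref{lem:linear}}

(a) Let $f_1,\dots,f_d:\mc E\to\R/\Z$ be such that $\sum_if_i(e_i)$ is the same for all stars. We show that each $f_i$ is constant. By duality this proves the first statement. The second follows by varying one of the two stars at a time.

Take a star frozen to $c$ in which every other colour occurs at least twice outside position $i$. Varying $y_i$ changes only $e_i$, so $f_i(c,y)$ does not depend on $y$. Doing the same with free stars, and varying their lists, shows that $f_i(*,y)$ does not depend on $y$. Now take a star frozen to $c$ in which $c'$ occurs exactly at positions $i$ and $j$, and replace $y_j$ by $*$. This changes $e_j$ from $(c,c')$ to $(c,*)$ and $e_i$ from $(c,c')$ to $(*,c')$, and it changes no other state. Hence $f_i(c,c')=f_i(*,c')$.

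(b) Let $L^\circ$ be the list of $d-2$ independent messages with law $\pi$, and put $p_1=\Pb(L^\circ=\{c\})=(1+o_q(1))q^{-2}$. For $e=(x,y)$ and $f=(x',y')$, let $p_1W(e,f)$ be the probability that $y$, $y'$ and these messages form a star with $e_1=e$ and $e_2=f$. Then
\[
K(e,f)=\frac{p_1}{N_{d-1}}\,\frac{\pi(y')}{\pi(x)}\,W(e,f).
\]
So $KS$ is similar to $(p_1/N_{d-1})WS$, where $p_1/N_{d-1}=(1+o_q(1))/q$.

The case $|L^\circ|=1$ contributes $\one\{x=x'\ne*\}$ to $W$. Suppose that $|L^\circ|\ge2$. If $x$ is a colour, then $L^\circ=\{x,y'\}$, and $x'$ is determined by $x$, $y$ and $y'$. This case and its mirror image give $O_q(q^3)$ entries of size $O_q(q^{-2})$. The entries with $x=x'=*$ all equal $\Pb(|L^\circ|\ge2)/p_1+O_q(1/q)$. By symmetry, they have a common value $b=\frac12+o_q(1)$ whenever $y$ and $y'$ are distinct colours, which excludes only $O_q(q)$ of them.

Thus $W=UU^{\sf T}+E$, where $U$ has the columns $\one\{x=c\}$, $c\in[q]$, and $\sqrt b\,\one\{x=*\}$. Here $\|U\|^2\le q+1$, and $E$ has Frobenius norm $O_q(q^{-1/2})$. With $v=(1,\dots,1,\sqrt b)^{\sf T}$,
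\[
B:=U^{\sf T}SU=vv^{\sf T}-\operatorname{diag}(1,\dots,1,0).
\]
This symmetric matrix has one eigenvalue which is at least $q-1$, and all others lie in $[-1,0]$. For complex $w$ with $|w|=q^{1/3}$, the resolvent
\[
(w-UU^{\sf T}S)^{-1}=w^{-1}\big(1+U(w-B)^{-1}U^{\sf T}S\big)
\]
has norm $O_q(q^{1/3})$. So for $0\le u\le1$, the matrix $(UU^{\sf T}+uE)S$ has no eigenvalue on this circle. By continuity, $WS$ has exactly one eigenvalue outside it, counted with multiplicity. This must correspond to the eigenvalue $1$ of $KS$. \qed

\subsubsection*{Proof of Lemma \ref{lem:overlap}}

Write $\rho_{ij}=w_ip_{ij}/q$, where each $p_i$ is a probability vector and $w_i=1+O_q(1/q)$. Put
\[
D_i=\log q-H(p_i),\qquad Q_i=\frac{q\|p_i\|_2^2-1}{q-1},\qquad\Delta_i=D_i-Q_i\log q,\qquad Q=\frac1q\sum_iw_iQ_i .
\]
Since $\sum_iw_i(w_i-1)=\sum_i(w_i-1)^2=O_q(1/q)$, we have
\[
1-\frac2q+\sum_{i,j}\rho_{ij}^2=\Big(1-\frac1q\Big)^2\Big(1+\frac Q{q-1}\Big)+O_q\Big(\frac{Q(1-Q)}{q^2}+\frac1{q^3}\Big).
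\]
Also $H(\rho)\le2\log q-\frac1q\sum_iw_iD_i$. As $d\le(2q-1)\log q$,
\[
\frac d2\log\Big(1+\frac Q{q-1}\Big)\le\Big(Q+\frac{Q(1-Q)}{2q}+O_q(q^{-2})\Big)\log q .
\]
The hypothesis on $f(\rho)$ therefore implies
\begin{equation}\label{eq:rows}
\sum_iw_i\Delta_i\le\frac12+o_q(1)+CQ(1-Q)\log q .
\end{equation}

Call a row \emph{heavy} if it has an entry of at least $1-\epsilon$, and \emph{light} otherwise. If all entries of $p_i$ are at most a constant $M$, then \eqref{eq:phi} gives $Q_i\log q\le(M+o_q(1))D_i$. So each light row has $\Delta_i\ge\epsilon D_i/2$, and one of the following holds.
\begin{enumerate}
\item[(i)] All its entries are at most $\epsilon$, and $\Delta_i\ge0.98D_i$.
\item[(ii)] It has an entry larger than $\epsilon$, and $\Delta_i\ge(\epsilon^2/4)\log q$.
\end{enumerate}

Suppose that there are $B$ heavy and $N=q-B$ light rows. We may assume that $N\ge1$. The large entries of the heavy rows lie in distinct columns, which form a set $\mc J$. For a heavy row, let $1-u_i$ be its largest entry, and let $\tau_i\le u_i$ be its mass outside $\mc J$. Then $2u_i(1-u_i)\le1-Q_i\le3u_i$, and
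\[
H(p_i)\le u_i\log(2e/u_i)+(u_i-\tau_i)\log q+\tau_i\log N .
\]
Treating $u_i\ge q^{-1/2}$ and $u_i<q^{-1/2}$ separately, we get
\[
\Delta_i\ge(1-2u_i)u_i\log q-u_i\log\frac{2e}{u_i}+\tau_i\log\frac qN\ge20u_i+\tau_i\log\frac qN-\frac Cq .
\]
Put $u=\sum u_i$ and $\tau=\sum\tau_i\le u$. We have $qQ(1-Q)\le C(BN/q+u+\sum_{\rm light}Q_i)$, so \eqref{eq:rows} becomes
\begin{equation}\label{eq:rows2}
\sum_{\rm light}\Delta_i+19u+\tau\log\frac qN\le\frac12+\frac{CB}q+o_q(1)\Big(1+\frac{BN}q\Big).
\end{equation}
Comparing row sums with column sums, over $\mc J$ or over its complement, also gives
\begin{equation}\label{eq:mass}
\sum_{\rm light}p_i(\mc J)\le2\tau+\frac{C\min(B,N)}q=2\tau+o_q\Big(\frac{BN}q\Big).
\end{equation}

If $B=0$, then \eqref{eq:rows2} excludes rows of type (ii), as required. It remains to rule out $B\ge1$.

Suppose first that $N>\sqrt q$. Apply \eqref{eq:var} to $p_i$ with the function $-5\cdot\one_{\mc J}$. This gives $D_i\ge0.99B/q-5p_i(\mc J)$, so light rows of both types satisfy $\Delta_i\ge0.97B/q-5p_i(\mc J)$. Since $CB/q=o_q(BN/q)$, inequalities \eqref{eq:rows2} and \eqref{eq:mass} yield $0.9BN/q\le\frac12+o_q(1)$. This is impossible, as $BN\ge q-1$.

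Now suppose that $N\le\sqrt q$. The right-hand side of \eqref{eq:rows2} is at most $CN$, so $\tau\le N/5$. By \eqref{eq:mass}, at least $N/3$ light rows have $p_i(\mc J)\le\frac34$. Each of them puts mass at least $\frac14$ on at most $\sqrt q$ columns, so it has $D_i\ge\frac18\log q-\log2$. This contradicts \eqref{eq:rows2}. \qed

\subsubsection*{Proof of Lemma \ref{lem:subadd}}

(a) We may assume that $A\ne\emptyset$. For $c\in A$, let $p_c$ be the law of $\iota(c)$, and put $g_c=p_c-1/d$ and $D_c=D(\iota(c))$. Reveal the positions in an order $c_1,c_2,\dots$. Given the earlier positions, the reference law of $\iota(c_j)$ is uniform on the unused ones. Its average $u_j$ satisfies
\[
du_j-1=-\frac d{d-j+1}\sum_{l<j}g_{c_l}.
\]
By the chain rule, joint convexity and $\log x\le x-1$,
\[
D(\iota)\ge\sum_j\Big(D_{c_j}-\sum_ip_{c_j}(i)\log\big(du_j(i)\big)\Big)\ge\sum_cD_c+\sum_{l<j}\frac d{d-j+1}\langle g_{c_j},g_{c_l}\rangle .
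\]
Averaged over all orders, the last sum becomes $b\big(\|\sum_cg_c\|_2^2-\sum_c\|g_c\|_2^2\big)$ for some $0\le b\le1$. By \eqref{eq:phi}, $\|g_c\|_2^2\le D_c/(\log d-1)$. Hence $D(\iota)\ge(1-o_q(1))\sum_cD_c$.

Put $\tau_i=\sum_cp_c(i)$ and $\tau=|A|/d=o_q(1)$. Then
\[
D(s_i)=\sum_c\frac1d\varphi\big(dp_c(i)\big)+(1-\tau)\varphi\Big(\frac{1-\tau_i}{1-\tau}\Big).
\]
The second term is at most $2(\tau_i-\tau)^2$. By convexity and \eqref{eq:phi}, the first is at least $(\log(1/\tau)-1)(\tau_i-\tau)^2$. Summing over $i$ gives $\sum_iD(s_i)\le(1+o_q(1))\sum_cD_c$.

(c) Let $\lambda$ be $\pi$ conditioned to avoid $L\cup A$. Under the reference law, the $d-|A|$ non-special messages are independent with law $\lambda$, conditioned on an event $\mc C$. This event says that each colour outside $L\cup A$ occurs at least twice if the label is frozen, and at least once if it is free. If there is no such colour, then (b) and (c) are immediate. Otherwise, each of them occurs on average
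\[
\rho\ge(d-q)a\ge2\log q-C
\]
times before the conditioning. By \eqref{eq:occupancy}, $\mc C$ fails with probability $O_q(q^{-1}\log q)$, even if one message is prescribed. So the reference law $\hat\lambda$ of one message satisfies $\hat\lambda/\lambda=1+O_q(q^{-1}\log q)$.

(b) Special positions are deterministic, and we ignore them. Let $f_i$ be the density of the given law of $y_i$ with respect to $\hat\lambda$. By \eqref{eq:var}, it suffices to prove
\begin{equation}\label{eq:mgf}
\log\E_0\prod_if_i(y_i)\le q^{-3/2}\sum_iD(y_i).
\end{equation}
Let $\lambda+\Delta_i$ be the probability distribution proportional to $\lambda f_i$, and put
\[
h_i(y)=\Big(\sqrt{\lambda(y)+\Delta_i(y)}-\sqrt{\lambda(y)}\Big)^2,\qquad h=\sum_{i,y}h_i(y).
\]
We have $\sum_y\lambda(\sqrt{f_i}-1)^2\le2D(y_i)$. Normalising a vector at most doubles its distance from a unit vector, so $h\le8\sum_iD(y_i)$.

Let $G(t)$ be the probability of $\mc C$ for independent messages with laws $\lambda+t\Delta_i$, and put $v_i=\sum_y\Delta_i(y)\hat\lambda(y)/\lambda(y)$. Then $\sum_y\lambda f_i=1/(1+v_i)$ and $G'(0)=G(0)\sum_iv_i$. The left-hand side of \eqref{eq:mgf} is therefore
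\begin{equation}\label{eq:taylor}
\log\frac{G(1)}{G(0)}-\sum_i\log(1+v_i)\le\frac{G(1)-G(0)-G'(0)}{G(0)}+\sum_iv_i^2 .
\end{equation}
Here $G(0)\ge\frac12$. By (c), $|v_i|\le Cq^{-1}\log q\,\|\Delta_i\|_1$, so $\sum_iv_i^2\le q^{-1.9}h$.

For a colour $c\notin L\cup A$, put $w_c=\sum_i|\Delta_i(c)|$ and $\eta_c=\sum_ih_i(c)$. By Cauchy--Schwarz, $w_c^2\le2\eta_c(2\rho+w_c)$. Call $c$ \emph{regular} if $w_c\le\rho/100$. Regular colours have $w_c^2\le5\rho\eta_c$. Irregular colours have $w_c\le402\eta_c$, and so there are at most $h$ of them.

Let $\mc C_{\rm r}\supset\mc C$ be the event which imposes the requirements of $\mc C$ on the regular colours only, and let $G_{\rm r}(t)\ge G(t)$ be its probability. A first or second derivative of $G$ or $G_{\rm r}$ is a sum over one or two positions. Call a colour \emph{scarce} if it occurs at most once in the other positions. By \eqref{eq:occupancy}, a regular colour is scarce with probability at most $p:=C\rho e^{-0.99\rho}$ for every $t\in[0,1]$. At $t=0$ the same bound holds for all colours. Two such colours are both scarce with probability at most $p^2$. Note that $\rho p\le q^{-1.9}$.

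Each $\Delta_i$ has total mass zero. So in a derivative we may replace the indicator by its difference from the value it takes when $y_i=*$. This difference vanishes unless $y_i$ is a scarce colour. For $0\le t\le1$, we obtain
\[
|G_{\rm r}''(t)|\le2p\sum_{\rm regular}w_c^2+2p^2\Big(\sum_{\rm regular}w_c\Big)^2\le C\rho ph .
\]
The event $\mc C_{\rm r}\setminus\mc C$ also requires some irregular colour to be scarce. Since $\sum_cw_c\le2d$, it follows that
\[
G_{\rm r}(0)-G(0)\le ph,\qquad|G_{\rm r}'(0)-G'(0)|\le p\sum_{\rm irregular}w_c+2dp^2h\le Cph .
\]
Taylor's theorem for $G_{\rm r}$ now gives $G(1)-G(0)-G'(0)\le Cq^{-1.9}h$. With \eqref{eq:taylor}, this proves \eqref{eq:mgf}. \qed

\end{document}
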